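\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathfrak G}
\newcommand{\HH}{\mathfrak H}
\newcommand{\Can}{\mathcal C}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The exact universal theory of the hyperfinite factor]
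{The exact universal theory of the hyperfinite II$_1$ factor is
$\Pi^1_1$-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Goldbring and Hart proved that the values of universal sentences in the
hyperfinite II$_1$ factor cannot be computed. We strengthen their theorem by
showing that, even when the value is known to be $1$, it is
$\Sigma^1_1$-complete to decide whether it is attained. Once strict
inequalities are admitted, the universal theory is therefore
$\Pi^1_1$-complete, which is the largest complexity it could have. The same
holds for every computably presented II$_1$ factor. We also find an $n$ such
that, in every separable II$_1$ factor, the moments of degree at most two of
$n$-tuples of contractions form a set that is not Borel.
\end{abstract}

\maketitle

\section{Introduction}

Let $\R$ be the hyperfinite II$_1$ factor. To a synchronous nonlocal game $\G$,
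Goldbring and Hart \cite{GH} attach a universal sentence $\sigma_\G$, the
supremum of the winning probability over all strategies. They prove that the
universal theory of $\R$ is not computable by showing that no algorithm
separates $\sigma_\G^\R=1$ from $\sigma_\G^\R\le\frac12$. We prove the
following extension.

\begin{main}
Let $S\subseteq W\subseteq\N$, where $W$ is computably enumerable and $S$ is
$\Sigma^1_1$. There is a computable sequence of synchronous games $\G_e$ such
that:
\begin{enumerate}
\item if $e\notin W$, then $\sigma_{\G_e}^\R\le\frac12$;
\item if $e\in W\setminus S$, then $\sigma_{\G_e}^\R=1$ and the supremum is not
attained in $\R$;
\item if $e\in S$, then $\sigma_{\G_e}^\R=1$ and the supremum is attained in
$\R$.
\end{enumerate}
No other pair $S\subseteq W$ admits such a sequence.
\end{main}

When $W$ is the halting set, this contains the theorem of \cite{GH}. The new
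content is in $S$. By the \textbf{exact universal theory} of a II$_1$ factor $M$
we mean the set of true statements of the forms
\[
\text{``$\varphi(x)\le q$ for all $x\in M_1^n$''}\qquad\text{and}\qquad
\text{``$\varphi(x)<q$ for all $x\in M_1^n$''},
\]
where $M_1$ is the unit ball, $\varphi$ is a restricted quantifier-free formula
in the sense of \cite{GH}, and $q$ is rational. Statements of the first form
record the universal theory of \cite{GH}. For $\R$ they can be decided from the
halting problem, so the lower bound of \cite{GH} on their Turing degree cannot
be raised. Statements of the second form turn out to be far more complicated.

\begin{cor*}
The exact universal theory of $\R$ is $\Pi^1_1$-complete. So is the universal
theory of $\R$ as a $*$-ring in classical first-order logic.
\end{cor*}

In particular, these theories are not hyperarithmetical. They cannot be computed
even from the complete continuous theory of $\R$, which is hyperarithmetical
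\cite{GH2}.

The earlier lower bounds that we know of for problems of this kind all lie in
the arithmetical hierarchy. Slofstra \cite{Slo} proved that perfect play is
undecidable and that the entangled value need not be attained in finite
dimensions. By MIP*=RE \cite{MIP}, the existence of a perfect
finite-dimensional strategy is $\Sigma^0_1$-complete. Mousavi, Nezhadi and Yuen
\cite{MNY} showed that having entangled value $1$ is $\Pi^0_2$-complete. For
new proofs of these two theorems see \cite{FQXY}, and for more on the
complexity of perfect play see \cite{DM}. Fu, Miller and Slofstra \cite{FMS}
proved that membership in correlation sets of a fixed size is undecidable.
Arulseelan and Manzoor \cite{AM} carried the theorem of \cite{GH} over to
locally universal factors. We use MIP*=RE only to handle the set $W$. The
corollary above and the results below do not depend on it.

The main step, taken in Section 3, is an analog for $\R$ of the
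Davis--Putnam--Robinson--Matiyasevich theorem.

\begin{thm*}
A subset of $[-1,1]^k$ is $\Sigma^1_1$ if and only if it is the set of scalar
parameters for which some finite system of $*$-polynomial equations with
integer coefficients has a solution in $\R$.
\end{thm*}

The idea is to express by equations that a positive operator has trivial
kernel, although this is not a closed condition. We do so by showing that
property (T) prevents certain spectral measures from charging a closed set that
has no computable points. Section 4 converts equations into games, and Section 5
proves the Main Theorem.

Section 6 concerns moments. Let $X_M(n,d)$ be the set of vectors that list the
traces of all $*$-monomials of degree at most $d$ in a tuple from $M_1^n$. For
$M=\R$, these are the sets $X(n,d)$ in terms of which \cite{GH} reformulates
its result.

\begin{thm*}
There is an $n$ such that $X_M(n,2)$ is a complete analytic set, and hence not
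Borel, for every separable II$_1$ factor $M$. The set of rational points of
$X_\R(n,2)$ is $\Sigma^1_1$-complete.
\end{thm*}

By contrast, $X_M(n,1)$ is always compact, and so is $X_{\R^\U}(n,d)$. In
Section 7 we extend the corollary to all computably presented II$_1$ factors,
and we show that it does not extend to all separable ones.

\section{Some logic and some games}

All traces $\tau$ are faithful normal tracial states. We identify a scalar $a$
with $a1$ and put $I=[-1,1]$. A \textbf{symmetry} is a self-adjoint unitary. We
use freely that every nonzero corner of $\R$ and every $\R\otimes M_l(\mathbb
C)$ is isomorphic to $\R$, and that every II$_1$ factor contains $\R$.

Our reference for effective descriptive set theory is \cite{Mos}. A subset of
$I^k$, or of a countable product of discs, is \textbf{effectively closed} if its
complement is the union of a computable list of basic open sets. By compactness,
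emptiness of such a set is semidecidable, and its coordinate projections are
effectively closed. A set $S\subseteq I^k$ is $\Sigma^1_1$ if there are
uniformly effectively closed sets $F_s\subseteq I^k$, indexed by
$s\in\N^{<\N}$, such that
\begin{equation}\label{suslin}
a\in S\iff\text{there is $\alpha\in\N^\N$ with $a\in F_{\alpha|j}$ for all
$j\ge1$.}
\end{equation}
Equivalently, $S$ is defined by an existential quantifier over $\N^\N$ followed
by an arithmetical condition. The same definition applies to subsets of $\N$.
The complements of $\Sigma^1_1$ sets are the $\Pi^1_1$ sets.

\begin{defn}
Let $r\in2^\N$. A tracial von Neumann algebra is \textbf{$r$-presented} if it is
generated by a sequence of contractions whose $*$-moments are uniformly
computable from $r$. If $r$ is computable, the algebra is \textbf{computably
presented}.
\end{defn}

Every separable algebra is $r$-presented for some $r$. The factor $\R$ is
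computably presented, and so is the von Neumann algebra of any finitely
generated group with solvable word problem.

\begin{lem}\label{upper}
If $M$ is $r$-presented, then its unitary group has a $\|\cdot\|_2$-dense
sequence whose $*$-moments are uniformly computable from $r$. If $M$ is
computably presented, then the sets $X_M(n,d)$ are uniformly $\Sigma^1_1$, and
both the exact universal theory of $M$ and its universal theory as a $*$-ring
are $\Pi^1_1$.
\end{lem}

\begin{proof}
Take the unitaries $\exp(ih)$, where $h$ is a self-adjoint $*$-polynomial over
$\mathbb Q(i)$ in the generators. They are dense by the Kaplansky density
theorem, and power series compute their moments. Every contraction in $M$ is an
average of two unitaries, so averages of pairs give a similar dense sequence in
$M_1$. An element of $M_1$ is thus named by a rapidly Cauchy sequence of indices,
and an element of $M$ by such a sequence and an integer scale. Moments are
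computable from names. Each existential statement in question therefore asserts
the existence of names with an arithmetical property.
\end{proof}

We identify $2^\N$ with the middle-thirds Cantor set $\Can\subseteq[0,1]$. Let
$\Phi^\rho_j$ be the $j$th partial function computable from the oracle
$\rho\in\Can$, and set
\[
K^\rho=\{\xi\in\Can\ :\ \xi_j\ne\Phi^\rho_j(j)\text{ whenever
$\Phi^\rho_j(j)$ is defined}\}.
\]
This set is nonempty and compact, and none of its elements is computable from
$\rho$. The set $\{(\rho,\xi):\rho\in\Can,\ \xi\in K^\rho\}$ is effectively
closed.

\begin{defn}
A point $\rho\in\Can$ is \textbf{suitable for $M$} if $M$ is $r$-presented for
some $r$ that computes no element of $K^\rho$.
\end{defn}

If $M$ is $r$-presented, then $r$ is suitable for $M$. So every separable
algebra has a suitable point, and $0$ is suitable for every computably presented
algebra.

A \textbf{synchronous game} $\G$ with $n$ questions and $m$ answers consists of a
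rational probability distribution $\mu$ on pairs of questions and a predicate
$D(v,w,i,j)\in\{0,1\}$ with $D(v,v,i,j)=0$ for $i\ne j$. A \textbf{strategy in
$M$} is a family of projection valued measures (PVMs) $(P_{v,i})_{i\le m}$ in
$M$, one for each question $v$. Its \textbf{correlation} is
$p(i,j|v,w)=\tau(P_{v,i}P_{w,j})$. We write $C_M(n,m)$ for the set of these
correlations. The sentence $\sigma_\G$ is the supremum over all strategies of
\[
\psi_\G(P)=\sum_{v,w}\mu(v,w)\sum_{i,j}D(v,w,i,j)\tau(P_{v,i}P_{w,j}).
\]
A strategy, or its correlation, is \textbf{perfect} if $\psi_\G(P)=1$. By
\cite[Theorem 3.6]{KPS}, $\sigma_\G^\R$ is at most the entangled value
$\val^*(\G)$. We use MIP*=RE in the following form; see also
\cite[Section 3]{GH}.

\begin{fact}[\cite{MIP}]\label{mip}
From a Turing machine one can compute a synchronous game that has a perfect
strategy in a matrix algebra if the machine halts, and has entangled value at
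most $\frac12$ otherwise.
\end{fact}

\section{Diophantine sets over a II$_1$ factor}

A \textbf{system} is a finite set of $*$-polynomial equations with rational
coefficients, whose variables range over contractions. One can clear
denominators, and one can replace the bound on a variable $x$ by an equation
$x^*x+y^*y=1$. So the solvability of a system is an existential statement about
$*$-rings.

A \textbf{commuting tuple} is a tuple $x$ of commuting self-adjoint
contractions. Its joint distribution under $\tau$ is a measure $\law(x)$ on a
cube $I^k$. A measure is \textbf{concentrated on} a set if that set contains a
conull Borel set.

\subsection*{Infinite paths}

For tuples $x,X$ of equal length, we write $x\preceq X$ if there are
contractions $v_1,v_2$ with
\[
v_1^*v_1+v_2^*v_2=1,\qquad X_iv_1=v_1x_i,\qquad X_iv_2=v_2x_i
\quad\text{for all }i.
\]
When this condition appears in a system, $v_1$ and $v_2$ are new variables. A
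\textbf{path} through a relation $C\subseteq I^k\times I^k$ is an infinite
sequence $a_0,a_1,\dots$ with $(a_j,a_{j+1})\in C$ for all $j$. Fix orthogonal
projections $p_0,p_1,\ldots\in\R$ with $\tau(p_j)=2^{-j-1}$.

\begin{lem}\label{path}\leavevmode
\begin{enumerate}
\item If $x$ and $X$ are commuting tuples and $x\preceq X$, then
$\law(x)\ll\law(X)$.
\item Let $x$ and $(X,X')$ be commuting tuples with $x\preceq X$ and
$X'\preceq X$. If $\law(X,X')$ is concentrated on a Borel relation $C$, then
$\law(x)$ is concentrated on the set of starting points of paths through $C$.
\item Let $a_0,a_1,\ldots\in I^k$, and put $X=\sum_ja_jp_j$ and
$X'=\sum_ja_{j+1}p_j$. Then $a_0\preceq X$ and $X'\preceq X$ in $\R$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The $v_l$ intertwine the two Borel functional calculi. Hence
$1_B(x)=\sum_lv_l^*1_B(X)v_l$ for every Borel set $B$.

(2) Let $\nu=\law(X)$ and disintegrate
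$\law(X,X')=\int\delta_a\otimes\nu_a\,d\nu(a)$. By (1) we have
$\int\nu_a\,d\nu(a)\ll\nu$. So if $B$ is $\nu$-conull, then $\nu_a(B)=1$ for
$\nu$-almost every $a$. Write $C_a$ for the section of $C$ at $a$, and put
\[
B_0=\{a:\nu_a(C_a)=1\},\qquad B_{j+1}=\{a\in B_j:\nu_a(B_j)=1\}.
\]
Then $B=\bigcap_jB_j$ is conull for $\nu$, and hence for $\law(x)$. Every
$a\in B$ satisfies $\nu_a(B\cap C_a)=1$, so it has a $C$-successor in $B$. Thus
every point of $B$ starts a path.

(3) Split each $p_j$ into two projections $p_{j,1},p_{j,2}$ of trace
$\tau(p_{j+1})$. For $l=1,2$, let $v_l$ be the sum over $j$ of partial
isometries from $p_{j,l}$ onto $p_{j+1}$. These witness $X'\preceq X$. For
$a_0\preceq X$, split $1$ into two halves and map each of them onto $p_0$.
\end{proof}

\subsection*{Effectively closed sets}

A system $E(x,y)$ \textbf{expresses} a closed set $P\subseteq I^k$ if:
\begin{itemize}
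\item in every solution in a tracial von Neumann algebra, $x$ is a commuting
tuple and $\law(x)$ is concentrated on $P$;
\item for every $a\in P$, there is a solution in $\R$ with $x=a$.
\end{itemize}
Working in each corner $p_j\R p_j$ separately, we then also obtain a solution
with $x=\sum_ja_jp_j$, for any points $a_j\in P$. We abbreviate a copy of such a
system, with new auxiliary variables $y$, by ``$x\in P$''.

\begin{prop}\label{closed}
Every effectively closed set $P\subseteq I^k$ is expressed by a system.
\end{prop}

\begin{proof}
Suppose first that $P$ is obtained by finite unions and intersections from
rational affine inequalities $f\ge0$. Replace each inequality by an equation
$f-Ny^2=0$, where $y$ is a new variable and $N\ge\sup_{I^k}|f|$ is a positive
integer. Encode unions by products and intersections by sums of squares.
Finally, require all variables to be self-adjoint and to commute. The resulting
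system expresses $P$.

For general $P$, we use the familiar simulation of Turing machines by piecewise
affine maps \cite{Moo}. Every $t\in I$ has an expansion
$t=\sum_{j\ge1}\epsilon_j2^{-j}$ with $\epsilon_j=\pm1$. Take a Turing machine
with one binary work tape, initially zero, and $k$ read-once input streams, such
that the machine halts if and only if its streams are expansions of the
coordinates of a point outside $P$.

Code a configuration by a point $(q,\beta,\gamma,t_1,\dots,t_k)\in I^{k+3}$.
Here $q$ is one of finitely many rationals naming the states,
$\beta,\gamma\in\Can$ are the two halves of the work tape, and $t_i$ is the
number represented by the unread part of the $i$th stream. The first bit of
$\gamma$ equals $b$ exactly when $2b\le3\gamma\le2b+1$. Removing this bit gives
$3\gamma-2b$, while prefixing a bit $b$ gives $(\gamma+2b)/3$. The same applies
to $\beta$. To read from the $i$th stream is to choose $\epsilon=\pm1$ with
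$2t_i-\epsilon\in I$ and to replace $t_i$ by $2t_i-\epsilon$.

The instructions of the machine thus define a relation $C$ of the form treated
in the first paragraph, in which halting configurations have no successor. Let
$q_0$ be the initial state. The paths starting at $(q_0,0,0,a)$ are exactly the
nonhalting runs on expansions of $a$, so there is such a path if and only if
$a\in P$. Consider the system saying that $x$ is a commuting tuple and that
\[
(X,X')\in C,\qquad X'\preceq X,\qquad(q_0,0,0,x)\preceq X.
\]
By parts (2) and (3) of Lemma \ref{path}, it expresses $P$.
\end{proof}

\subsection*{Property (T)}

Let $\Gamma\subseteq\SL_5(\Z)$ be the group of block matrices
\[
\begin{pmatrix}1&v&t\\0&A&w\\0&0&1\end{pmatrix},\qquad A\in\SL_3(\Z),
\]
and let $z$ be the central element given by $A=1$, $v=w=0$ and $t=1$. The
following properties of $\Gamma$ are standard.

\begin{lem}\label{group}
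The group $\Gamma$ is finitely presented and has property (T). For every root of
unity $\lambda$, it has a finite-dimensional unitary representation sending $z$
to $\lambda$.
\end{lem}

\begin{proof}
The group is a semidirect product of a finitely generated nilpotent group and
$\SL_3(\Z)$, so it is finitely presented. The subgroups $\{w=0,\,t=0\}$ and
$\{v=0,\,t=0\}$ are isomorphic to $\Z^3\rtimes\SL_3(\Z)$, which has property (T)
\cite{BHV}. Every power of $z$ is a commutator of an element of the first
subgroup and an element of the second. Hence every element of $\Gamma$ is a
product of six elements of the two subgroups. A unit vector that is sufficiently
almost invariant is therefore moved by at most $\frac12$ by all of $\Gamma$, and
the circumcenter of its orbit is a nonzero invariant vector.

If $\lambda$ has order $q$, reduce $\Gamma$ modulo $q$ and take the
$\lambda$-eigenspace of $z$ in the regular representation of this finite group.
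\end{proof}

Fix a presentation $\Gamma=\langle g_1,\dots,g_l\mid R_1,\dots,R_b\rangle$ with
$g_1=z$. A \textbf{representation} is an $l$-tuple of unitaries satisfying these
relations. For any $l$-tuple $u$ of unitaries, put $h(u)=(u_1+u_1^*)/2$.

Property (T) limits the supply of representations in a separable factor. This
principle underlies the theorems of Ozawa \cite{Oz} and of Nicoara, Popa and
Sasyk \cite{NPS}. We need an effective version of it, in which the error does
not depend on how fast the test function oscillates.

\begin{lem}\label{effective}
Let $u$ be a representation in an $r$-presented algebra $M$, and let $\eta>0$.
There is an algorithm with oracle $r$ which, given a continuous piecewise linear
function $f:I\to I$ with rational vertices, computes $\tau(f(h(u)))$ to within
$\eta$.
\end{lem}

\begin{proof}
Fix a rational $\epsilon$ with $0<5\epsilon<\eta$. Using Bernstein polynomials,
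we may replace $f$, at a cost of $\epsilon$, by a rational polynomial with
$|f|\le1$ on $I$. By property (T), there is a rational $\delta>0$ such that, in
any unitary representation of $\Gamma$, a unit vector moved at most $\delta$ by
each $g_i$ is within $\epsilon$ of an invariant vector.

Let $v,v'$ be representations in a tracial von Neumann algebra $N$, with
$\|v_i-v_i'\|_2\le\delta$ for all $i$. Let $g_i$ act on $L^2(N)$ by
$\zeta\mapsto v_i\zeta v_i'^*$. There is an invariant $\zeta$ with
$\|\zeta-1\|_2\le\epsilon$. It satisfies $f(h(v))\zeta=\zeta f(h(v'))$, and so
\begin{equation}\label{rigid}
\|f(h(v))-f(h(v'))\|_2\le2\epsilon.
\end{equation}

Now regard $v_i,v_i'$ as the generators of a free group $F$. For $n\ge1$, let
$Y_n$ be the set of positive definite class functions $\phi$ on $F$, with
$\phi(1)=1$ and extended linearly, such that for all $i$ and $j$
\begin{gather*}
\phi(R_j(v))=1,\qquad\re\phi(R_j(v'))\ge1-\tfrac1n,\qquad
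2-2\re\phi(v_i^{-1}v_i')\le\delta^2,\\
|\phi(f(h(v)))-\phi(f(h(v')))|\ge3\epsilon.
\end{gather*}
These are decreasing subsets of a product of discs, and they are effectively
closed uniformly in $f$ and $n$. By the GNS construction and \eqref{rigid}, their
intersection is empty. So some $Y_n$ is empty, and we can find such an $n$ by
searching.

Fix, independently of $f$, a tuple $u^0$ from the dense sequence of Lemma
\ref{upper} with $\|u_i-u_i^0\|_2<\delta/2$ for all $i$. Using the oracle,
search that sequence for a tuple $u'$ such that
\[
\|u_i'-u_i^0\|_2<\delta/2\quad\text{and}\quad\re\tau(R_j(u'))>1-\tfrac1n
\quad\text{for all }i,j.
\]
The search ends, because these conditions are open and $u$ satisfies them. The
class function defined by $(u,u')$ meets the first three conditions for
membership in the empty set $Y_n$, so it violates the last. Thus
$\tau(f(h(u')))$ is within $3\epsilon$ of $\tau(f(h(u)))$. We compute the former
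to within $\epsilon$ and output the result.
\end{proof}

The next proof is a majority vote, like the one used by Jockusch and Soare
\cite{JS} for Lebesgue measure.

\begin{prop}\label{null}
If $\rho$ is suitable for $M$ and $u$ is a representation in $M$, then
$K^\rho$ is a null set for $\law(h(u))$.
\end{prop}

\begin{proof}
Let $r$ witness suitability, let $\nu=\law(h(u))$, and suppose that
$\kappa=\nu(K^\rho)>0$. By outer regularity, there is a rational piecewise linear
function $\chi:I\to[0,1]$ that equals $1$ on $K^\rho$ and satisfies
$\int\chi\,d\nu<5\kappa/4$. For each $j$, compute a rational piecewise linear
function $d_j:I\to I$ with $d_j(\xi)=2\xi_j-1$ for $\xi\in\Can$. Put
$f_j=\max(-\chi,\min(\chi,d_j))$. Then $f_j=d_j$ on $K^\rho$, and
$|f_j|\le\chi$ everywhere.

If $\Phi_j^\rho(j)=0$, then $f_j=1$ on $K^\rho$, so $\int f_j\,d\nu>3\kappa/4$.
If $\Phi^\rho_j(j)=1$, then similarly $\int f_j\,d\nu<-3\kappa/4$. Use Lemma
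\ref{effective} to approximate $\int f_j\,d\nu$ to within $\kappa/2$. Set
$\xi_j=1$ if the approximation is positive, and $\xi_j=0$ otherwise. Then $\xi$
lies in $K^\rho$ and is computable from $r$, which contradicts the choice of $r$.
\end{proof}

\subsection*{All $\Sigma^1_1$ sets}

\begin{thm}\label{dprm}
For every $\Sigma^1_1$ set $S\subseteq I^k$, there is a system
$E_S(x,\omega,y)$ that requires $x$ to be a commuting tuple and $\omega$ to be
self-adjoint, and has the following properties.
\begin{enumerate}
\item For all $a\in S$ and $\rho\in\Can$, it has a solution in $\R$ with $x=a$
and $\omega=\rho$.
\item If $\rho$ is suitable for $M$, then $\law(x)$ is concentrated on $S$ in
every solution in $M$ with $\omega=\rho$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose sets $F_s$ as in \eqref{suslin}. List $\N^{<\N}$ computably and without
repetition as $s_1,s_2,\dots$, with $s_1$ the empty sequence. Let $C$ be the set
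of triples $(a,c,c')$, with $a\in I^k$ and
$c,c'\in\{0,1,\frac12,\frac13,\dots\}$, that satisfy the following condition:
\begin{quote}
if $c=1/n$ and $c'=1/n'$, then $s_{n'}$ extends $s_n$ by one term and
$a\in F_{s_{n'}}$.
\end{quote}
Since the points $1/n$ are isolated, $C$ is effectively closed. So is
\[
P=\{(c,\rho,t)\in I^3\ :\ \rho\in\Can,\ \dist(t,K^\rho)\le c\},
\]
being a projection of an effectively closed set. By Proposition \ref{closed}, we
can form the system $E_S$ saying that $x$ is a commuting tuple, that $u$ is a
representation of $\Gamma$, and that
\begin{gather*}
(X,c,c')\in C,\qquad(c,\omega,h(u))\in P,\\
(X,c')\preceq(X,c),\qquad(x,1)\preceq(X,c).
\end{gather*}

(1) Let $\alpha$ witness $a\in S$, and write $\alpha|j=s_{n_j}$, so that
$n_0=1$. Put $x=X=a$, $\omega=\rho$, $c=\sum_jp_j/n_j$ and
$c'=\sum_jp_j/n_{j+1}$. Since $K^\rho$ is nonempty, there is for each $j$ a root
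of unity $\lambda_j$ with $\dist(\re\lambda_j,K^\rho)\le1/n_j$. Lemma
\ref{group} gives a representation in $p_j\R p_j$ that sends $z$ to
$\lambda_jp_j$. Let $u$ be the sum of these representations. The conditions
involving $C$ and $P$ can then be solved corner by corner. The other two hold by
Lemma \ref{path}(3).

(2) The measure $\law(c,\rho,h(u))$ is concentrated on $P$, where $c=0$ implies
$t\in K^\rho$. By Proposition \ref{null}, $\law(c)$ has no atom at $0$. By Lemma
\ref{path}(1), neither does $\law(c')$. Hence the law of $((X,c),(X,c'))$ is
concentrated on the Borel relation
\[
\{((a,d),(a,d'))\ :\ (a,d,d')\in C,\ d>0,\ d'>0\}.
\]
A path through this relation that starts at $(a,1)$ lists the initial segments
of a witness $\alpha$ for $a\in S$. Now apply Lemma \ref{path}(2).
\end{proof}

Setting $\omega=0$, and using Lemma \ref{upper} for the converse, we obtain the
analog of the Davis--Putnam--Robinson--Matiyasevich theorem.

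\begin{cor}
Let $M$ be a computably presented II$_1$ factor. A set $S\subseteq I^k$ is
$\Sigma^1_1$ if and only if there is a system $E(x,y)$ such that $S$ is the set
of $a\in I^k$ for which $E(a,y)$ has a solution in $M$. \qed
\end{cor}

The argument of Lemma \ref{upper} also covers unknowns that range over all of
$M$, so the version stated in the introduction follows as well.

\section{From equations to games}

We now turn a system into a game. For use in Section 6, we arrange that the
correlation of the intended strategy depends only on a few chosen moments of the
solution.

Suppose that some variables $t_1,\dots,t_b$ of a system (possibly none) are
declared \textbf{public}, and that the system requires them to be symmetries. The
\textbf{public moments} of a solution are the real numbers $\tau(t_i)$ and
$\tau(t_it_j)$.

\begin{prop}\label{game}
From a system $E$ with public variables, one can compute a synchronous game
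$\HH$ with uniformly distributed question pairs, an integer $l$, a rational
affine map $\Lambda$ and a rational linear map $\Lambda'$ such that the
following hold for every tracial von Neumann algebra $N$.
\begin{enumerate}
\item If $\HH$ has a perfect strategy in $N$ with correlation $p$, then $E$ has a
solution in $N$ with public moments $\Lambda'(p)$.
\item If $E$ has a solution in $N$ with public moments $\mathbf m$, then $\HH$
has a perfect strategy in $N\otimes M_l(\mathbb C)$ with correlation
$\Lambda(\mathbf m)$, and $\Lambda'(\Lambda(\mathbf m))=\mathbf m$.
\end{enumerate}
\end{prop}

The proof passes through \textbf{constraint systems}, as in \cite{CM}. Such a
system has finitely many variables, each with a finite range. A constraint is a
set of variables together with a set of allowed assignments to them. A solution
in $N$ gives each variable a PVM, so that the PVMs within each constraint commute
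and their joint PVM is supported on the allowed assignments. A \textbf{trivial}
constraint allows all assignments, so it only imposes commutation. A variable
with range $\{\pm1\}$ is called \textbf{Boolean} and is identified with a
symmetry.

Encoding conjugation by commuting constraints, as in Step 2 below, is an idea of
Slofstra \cite{Slo}. Step 3 is the randomizing tableau of Dwork, Feige, Kilian,
Naor and Safra \cite{DFKNS}, which Mastel and Slofstra \cite{MS} applied to
nonlocal games.

\begin{proof}
We make three replacements. Each time, a solution of the new problem in $N$ gives
a solution of the old one in $N$, and a solution of the old problem in $N$ gives
a solution of the new one in a matrix algebra over $N$ of fixed size. Public
moments are preserved in both directions.

\emph{Step 1: all variables are symmetries.} Call an anticommuting pair of
symmetries a \textbf{qubit}. Add a qubit $(X,Z)$ to the system. It generates
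$2\times2$ matrix units $e_{ij}$, which are rational polynomials in $X$ and $Z$.
Replace each variable $x$ that is not public by $\sum_ie_{i1}s_xe_{2i}$, where
$s_x$ is a new symmetry. This expression is the $(1,2)$ entry of $s_x$, so it is
a contraction. Conversely, any contraction $x$ is the $(1,2)$ entry of the
symmetry
\[
\begin{pmatrix}(1-xx^*)^{1/2}&x\\x^*&-(1-x^*x)^{1/2}\end{pmatrix}.
\]

\emph{Step 2: a Boolean constraint system.} Call the symmetries of Step 1,
together with the constants $\pm1$, \textbf{letters}. Clear denominators, double
each equation, and add terms $1+(-1)$ as needed. Each equation then has the form
$\sum_{j\in\{0,1\}^k}w_j=0$, where $w_j$ is a product of $L$ letters. We may use
the same $k$ and $L$ throughout.

Boolean constraints can require a pair $(X,Z)$ to be a qubit, by means of the
magic square \cite{Mer,CM}. This is a $3\times3$ array of symmetries that commute
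along each row and column, with product $-1$ along the last row and $1$ along the
other five lines. In any such array, the $(1,1)$ and $(2,2)$ entries anticommute.
Conversely, if $(X',Z')$ is a second qubit commuting with $(X,Z)$, then the rows
\[
(X,\,X',\,XX'),\qquad(Z',\,Z,\,ZZ'),\qquad(XZ',\,X'Z,\,XZX'Z')
\]
form such an array. So we may introduce qubits $(X_i,Z_i)$, $0\le i\le k$, that
commute with one another and with the letters. We use two devices.

(a) Let $e_j$ be the joint spectral projections of some of the $Z_i$, and let
$a_j$ be variables that commute with these $Z_i$. Then we can introduce a
variable equal to $\sum_je_ja_j$. Indeed, each $b_j=e_ja_j+1-e_j$ is a Boolean
function of commuting variables. The $b_j$ commute with one another, and their
product is $\sum_je_ja_j$.

(b) If $a,b,s$ are variables that commute with $X_0$ and $Z_0$, then we can
impose $b=sas$. Indeed, this equation says that the symmetry $X_0s$ commutes with
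$\frac12(1+Z_0)a+\frac12(1-Z_0)b$, and the latter is available by (a).

Now consider one equation $\sum_jw_j=0$. Let $e_j$ be the joint spectral
projections of $Z_1,\dots,Z_k$, and let $Q=\prod_{i=1}^k\frac12(1+X_i)$. The
unitary $V=\sum_je_jw_j$ is a product of $L$ symmetries of the form (a). Since
$Qe_jQ=2^{-k}Q$, we have $QVQ=2^{-k}Q\sum_jw_j$. The $w_j$ commute with the
matrix algebra generated by the qubits, in which $Q$ is a nonzero projection.
Hence the equation holds if and only if $QVQ=0$, that is, if and only if $Q$ and
$VQV^*$ are orthogonal.

Starting from the variable $1-2Q$ and applying (b) $L$ times, with each new
variable constrained to commute with $X_0$ and $Z_0$, we obtain a variable equal
to $1-2VQV^*$. Orthogonality is the constraint that these two variables are not
both $-1$. Doing this for every equation gives a Boolean constraint system $B$.
We may assume that each of its variables occurs in some constraint.

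\emph{Step 3: hiding.} Replace each variable $y$ of $B$ by five Boolean variables,
its \textbf{shares}, whose product stands for $y$. Let $c$ be a constraint of
$B$. By Barrington's theorem \cite{Bar}, every Boolean function is computed by a
program over the symmetric group $S_5$. Thus there are $J\ge2$, shares
$y^{(1)},\dots,y^{(J)}$ of variables of $c$ (with repetitions allowed), and maps
$\pi_j:\{\pm1\}\to S_5$ such that
\[
\pi_1(y^{(1)})\cdots\pi_J(y^{(J)})=1\iff
\text{the products of the shares satisfy }c.
\]
For this $c$, introduce $S_5$-valued variables $T_{i,j}$ ($0\le i\le5$,
$1\le j\le J$) and $U_{i,j}$ ($1\le i\le5$, $1\le j<J$). Put
$U_{i,0}=U_{i,J}=1$. Impose the following constraints, each instance separately:
\begin{itemize}
\item[(i)] $T_{0,j}=\pi_j(y^{(j)})$;
\item[(ii)] $T_{i,j}=U_{i,j-1}^{-1}T_{i-1,j}U_{i,j}$ for $i\ge1$;
\item[(iii)] $T_{5,1}\cdots T_{5,J}=1$;
\item[(iv)] a trivial constraint on each pair taken from the $T_{i,j}$, the
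$U_{i,j}$ and the shares of the variables of $c$.
\end{itemize}
Finally, for each public variable $t$, add a trivial constraint $[t]$ on its five
shares. Call the resulting constraint system $B'$.

In a solution of $B'$, all variables associated with $c$ commute, by (iv). By
(ii), all rows of $T$ have the same product. So (i) and (iii) show that the
products of the shares solve $B$.

Conversely, take a solution of $B$. Choose the first four shares of every
variable, and all the $U_{i,j}$, independently and uniformly at random. Define the
fifth shares so that the products are correct, and define the $T_{i,j}$ by (i) and
(ii). We realize the random choices in the diagonal of a matrix algebra. This
gives a solution of $B'$, which we call the \textbf{randomized solution}.

\emph{The game.} The questions of $\HH$ are the constraints of $B'$. The answers
to a question are its allowed assignments, padded to a common number by answers
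that always lose. Two assignments win if they agree on their common variables.
A solution of $B'$ is clearly a perfect strategy. In a perfect strategy, the
projections of any losing pair of answers are orthogonal. It follows that all
questions containing a given variable induce the same PVM for it, so we obtain a
solution of $B'$. The public moments are linear functions of the correlation on
the questions $[t]$. This defines $\Lambda'$ and proves (1).

For (2), it remains to compute the correlation of the randomized solution. Fix
two questions. Each is answered by measuring either the variables of one
constraint of $B$ or one public variable, and then using the random choices. The
joint outcome of the two measurements is independent of the random choices. With
probability one, it is consistent on common variables and satisfies the
constraints of $B$ concerned. Condition on such an outcome.

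A question contains variables $U_{i,j}$ from at most two rows $i$. So, for each
constraint $c$ concerned, we can fix a row $i_c\in\{1,\dots,5\}$ of $U$ that
neither question meets. Given the shares and all other rows of the arrays $U$, the
row $(T_{i_c,j})_j$ is uniformly distributed on the tuples with product $1$,
independently for different $c$. We may therefore treat this row as an independent
random choice, in place of $(U_{i_c,j})_j$. Then the entries $T_{i,j}$ with
$i\ge i_c$ do not depend on the shares, and an entry $T_{i,j}$ with $i<i_c$ depends
on only one share, namely $y^{(j)}$.

It follows that the answer to a question of type (i)--(iv) depends on at most two
shares. So the two answers involve at most four shares of any variable $y$, unless
$y$ is public and $[y]$ is one of the two questions. Any four shares of $y$ are
independent uniform signs, whatever the value of $y$. Hence the conditional
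distribution of the answers is a fixed rational distribution, which depends only
on the values of those $t$ for which $[t]$ was asked. The probabilities of these
values are $\frac12\tau(1\pm t)$ or $\frac14\tau((1\pm t)(1\pm t'))$. The
correlation is therefore a fixed rational affine function $\Lambda$ of the public
moments.
\end{proof}

\section{Proof of the main theorem}

\begin{prop}\label{hard}
For every $\Sigma^1_1$ set $S\subseteq\N$, there is a computable sequence of
synchronous games $\HH_e$, with uniformly distributed question pairs, such that:
\begin{enumerate}
\item $\sigma_{\HH_e}^\R=1$ for every $e$;
\item if $e\in S$, then $\HH_e$ has a perfect strategy in $\R$;
\item if $e\notin S$ and $0$ is suitable for $M$, then $\HH_e$ has no perfect
strategy in $M$.
\end{enumerate}
\end{prop}

\begin{proof}
The set $S'=I\setminus\{1/(e+1):e\notin S\}$ is $\Sigma^1_1$ and dense in $I$.
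Let $E_e$ be the system $E_{S'}$ of Theorem \ref{dprm}, together with the
equations $(e+1)x=1$ and $\omega=0$. Let $\HH_e$ be its game, with no public
variables. Then (2) and (3) follow from Theorem \ref{dprm} and Proposition
\ref{game}.

For (1), choose $a_j\in S'$ converging to $1/(e+1)$, and take solutions of
$E_{S'}$ in $\R$ with $x=a_j$ and $\omega=0$. They consist of contractions, so
they define a solution of $E_e$ in a nonprincipal ultrapower $\R^\U$. Hence
$\HH_e$ has a perfect strategy in $\R^\U\otimes M_l(\mathbb C)\cong\R^\U$. Since
PVMs in $\R^\U$ lift to sequences of PVMs in $\R$, we get $\sigma^\R_{\HH_e}=1$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\mathfrak F_e$ be the game that Fact \ref{mip} assigns to a machine which
halts exactly when $e\in W$. Let $\G_e$ be the product of $\mathfrak F_e$ and
$\HH_e$: the two games are played in parallel with independent questions, and
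both must be won. This game is synchronous.

If $e\notin W$, then
$\sigma_{\G_e}^\R\le\val^*(\G_e)\le\val^*(\mathfrak F_e)\le\frac12$. If $e\in W$,
we tensor a perfect matrix strategy for $\mathfrak F_e$ with strategies for
$\HH_e$ in $\R$. This shows that $\sigma_{\G_e}^\R=1$, and that the supremum is
attained if $e\in S$.

Conversely, suppose that $\G_e$ has a perfect strategy in $\R$. Fix a pair
$(v,w)$ of questions of $\mathfrak F_e$ that has positive probability. For a
question $q$ of $\HH_e$, take the PVMs for $(v,q)$ and $(w,q)$ and forget the
answer to $\mathfrak F_e$. Call the resulting PVMs $A_q$ and $B_q$. Then
$A_{q,i}B_{q',j}=0$ whenever $(i,j)$ loses on $(q,q')$. Taking $q=q'$ gives
$A_q=B_q$. So $(A_q)$ is a perfect strategy for $\HH_e$ in $\R$, and $e\in S$.

Finally, suppose that a computable sequence of games satisfies (1)--(3) for some
$S\subseteq W$. A search through matrix strategies for one of value greater than
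$\frac12$ enumerates $W$. By Lemma \ref{upper}, $S$ is $\Sigma^1_1$.
\end{proof}

\begin{cor}\label{complete}
The exact universal theory of $\R$ and the universal theory of $\R$ as a
$*$-ring are $\Pi^1_1$-complete under many-one reductions.
\end{cor}

\begin{proof}
Both are $\Pi^1_1$ by Lemma \ref{upper}. Apply Proposition \ref{hard} to a
$\Sigma^1_1$-complete set $S$. The perfect strategies for $\HH_e$ are the
solutions of finitely many integer $*$-polynomial equations $f_j(x)=0$, namely
the PVM relations and the orthogonality of losing pairs. Thus $e\notin S$ if and
only if these equations have no solution in $\R$. This is a universal sentence
about the $*$-ring $\R$. It is also the statement that
$-\sum_j\|f_j(x)\|_2<0$ for all tuples $x$ of contractions.
\end{proof}

\begin{remark}
There is an incompleteness statement to go with this. Let $T$ be any
$\Sigma^1_1$ set of classical first-order sentences that are true in the
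$*$-ring $\R$. The set of consequences of $T$ is again $\Sigma^1_1$. Hence some
game of value $1$ has no perfect strategy in $\R$, although $T$ does not prove
this.
\end{remark}

\section{Consequences for noncommutative moments}

An analytic set is \textbf{complete analytic} if every analytic subset of $2^\N$
is its preimage under some continuous map. Such a set is not Borel. The standard
example is the set of codes of ill-founded trees on $\N$, which is $\Sigma^1_1$.

\begin{thm}\label{moments}
There are $n$ and $m$ such that $C_M(n,m)$ and $X_M(nm,2)$ are complete analytic
for every separable II$_1$ factor $M$. If $M$ is computably presented, then the
rational points of either set form a $\Sigma^1_1$-complete set.
\end{thm}

\begin{proof}
Both sets are continuous images of Polish spaces, so they are analytic. The
effective upper bounds follow from Lemma \ref{upper}.

Obtain $S$ from $I$ by deleting the points $-\xi$ for which $\xi\in\Can$ does
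not code an ill-founded tree, and the points $1/(e+1)$ for which $e$ lies outside
a fixed $\Sigma^1_1$-complete set. Then $S$ is $\Sigma^1_1$, complete analytic,
and dense in $I$. Add to $E_S$ public symmetries $s_i,t_i$ ($1\le i\le4$) and the
equations
\[
s_it_i+t_is_i=2b_i,\qquad\text{where }
(b_1,b_2,b_3,b_4)=(x,x^2,\omega,\omega^2).
\]
Let $\HH,\Lambda,\Lambda'$ be given by Proposition \ref{game}, and let $\HH$ have
$n$ questions and $m$ answers. None of this depends on $M$.

When $x=a$ and $\omega=\rho$ are scalars, the new equations are solved by
\begin{equation}\label{pair}
s_i=Z_i,\qquad t_i=b_iZ_i+(1-b_i^2)^{1/2}X_i,
\end{equation}
where the $(X_i,Z_i)$ are qubits in separate tensor factors. Let
$\mathbf m(a,\rho)$ be the resulting vector of public moments. Each of its
coordinates is one of $0,1,a,a^2,\rho,\rho^2$. So
$p(a,\rho)=\Lambda(\mathbf m(a,\rho))$ is a polynomial map with rational
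coefficients. We claim that, if $\rho$ is suitable for $M$, then for all $a\in I$
\begin{equation}\label{reduction}
a\in S\iff p(a,\rho)\in C_M(n,m).
\end{equation}

For $a\in S$, the point $p(a,\rho)$ is a perfect correlation in
$C_\R(n,m)\subseteq C_M(n,m)$, and $\Lambda'(p(a,\rho))=\mathbf m(a,\rho)$. Since
$S$ is dense, this identity and the vanishing of the losing entries of
$p(a,\rho)$ persist for all $a\in I$. Now suppose that $p(a,\rho)\in C_M(n,m)$. A
strategy with this correlation is perfect. It gives a solution in $M$ with
\[
\tau(x)=a,\qquad\tau(x^2)=a^2,\qquad\tau(\omega)=\rho,\qquad
\tau(\omega^2)=\rho^2.
\]
As $x$ and $\omega$ are self-adjoint, $x=a$ and $\omega=\rho$. Theorem
\ref{dprm}(2) gives $a\in S$, which proves \eqref{reduction}.

Every separable $M$ has a suitable $\rho$, so $C_M(n,m)$ is complete analytic. If
$M$ is computably presented, we take $\rho=0$ and use the rational points
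$p(1/(e+1),0)$.

We turn to $X_M(nm,2)$. For any strategy, the moments of degree at most two of the
symmetries $y_{v,i}=2P_{v,i}-1$ are a fixed rational affine function $\Theta(p)$
of its correlation $p$. Any tuple of contractions $y$ with moments $\Theta(p)$
satisfies
\begin{gather*}
\|y_{v,i}-y_{v,i}^*\|_2=0,\qquad\|y_{v,i}\|_2=1,\qquad
\Bigl\|1-\sum_i\tfrac12(1+y_{v,i})\Bigr\|_2=0,\\
\tfrac14\tau((1+y_{v,i})(1+y_{w,j}))=p(i,j|v,w),
\end{gather*}
because these are conditions on moments of degree at most two. They are closed
conditions on $p$, so the same holds when $p$ is a limit of correlations, as every
$p(a,\rho)$ is. Together they say that the elements $\frac12(1+y_{v,i})$ form a
strategy with correlation $p$. Hence \eqref{reduction} remains true with
$\Theta(p(a,\rho))\in X_M(nm,2)$ on its right side.
\end{proof}

For $\R$, we can also say exactly which sets are projections of sets of perfect
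correlations.

\begin{thm}
For $S\subseteq\mathbb R^k$, the following are equivalent:
\begin{enumerate}
\item $S$ is bounded, convex and $\Sigma^1_1$;
\item $S$ is the image, under a rational linear map, of the set of correlations
of perfect strategies in $\R$ for some synchronous game.
\end{enumerate}
\end{thm}

\begin{proof}
The set of correlations in (2) is bounded, and it is $\Sigma^1_1$ by Lemma
\ref{upper}. It is convex because $\R\oplus\R$, with any weights, embeds in $\R$.
So (2) implies (1).

Assume (1), and rescale so that $S\subseteq I^k$. Add to $E_S$ the equation
$\omega=0$ and public symmetries $s_i,t_i$ with $s_it_i+t_is_i=2x_i$ for
$i\le k$. Apply Proposition \ref{game}, and take the coordinates of $\Lambda'$
that give the numbers $\tau(s_it_i)=\tau(x_i)$. By Theorem \ref{dprm}(1) and the
formulas \eqref{pair}, the image of the set of perfect correlations contains $S$.
By Theorem \ref{dprm}(2), every point of the image is the barycenter of a
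probability measure concentrated on $S$. Such a barycenter lies in $S$. Otherwise
the measure would be concentrated on a supporting hyperplane through the
barycenter, and we could induct on the dimension.
\end{proof}

\section{A perspective on other II$_1$ factors}

The proof of Proposition \ref{hard}(3) made no use of hyperfiniteness. Recall
that $r$ has \textbf{PA degree} if it computes an element of $K^0$.

\begin{thm}
Let $M$ be a II$_1$ factor that is $r$-presented for some $r$ not of PA degree.
Then the exact universal theory of $M$ and its universal theory as a $*$-ring are
$\Pi^1_1$-hard. If $M$ is computably presented, both are $\Pi^1_1$-complete.
\end{thm}

\begin{proof}
The point $0$ is suitable for $M$, and $M$ contains $\R$. So the game $\HH_e$ of
Proposition \ref{hard} has a perfect strategy in $M$ if and only if $e\in S$. Now
argue as in Corollary \ref{complete}.
\end{proof}

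This applies, for example, to the free group factors $L(\mathbb F_n)$ and to
$L(\SL_3(\Z))$. Unlike the first assertion of Theorem \ref{moments}, it does
require some hypothesis beyond separability.

\begin{prop}
There is a separable II$_1$ factor that has the same continuous theory as $\R$ and
whose exact universal theory is arithmetical.
\end{prop}

\begin{proof}
Each of the countably many restricted quantifier-free formulas $\varphi$ attains
its supremum in $\R^\U$. Let $M$ be a separable elementary substructure of
$\R^\U$ that contains a maximizer for each of them. Then $\varphi<q$ holds
throughout $M_1^n$ if and only if $(\sup_x\varphi)^\R<q$, and similarly for
$\le$. The numbers $(\sup_x\varphi)^\R$ can be approximated computably from
below, so these conditions are arithmetical.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J. Arulseelan and A. Manzoor, \emph{The universal theory of locally
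universal tracial von Neumann algebras is not computable}, arXiv:2508.21709.

\bibitem{Bar} D. Barrington, \emph{Bounded-width polynomial-size branching
programs recognize exactly those languages in NC$^1$}, J. Comput. System Sci.
\textbf{38} (1989).

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property
(T)}, Cambridge University Press, 2008.

\bibitem{CM} R. Cleve and R. Mittal, \emph{Characterization of binary constraint
system games}, ICALP 2014.

\bibitem{DM} S. Douglas and N. Mghirbi, \emph{A trace costs one quantifier: the
exact complexity of perfect play in nonlocal games}, arXiv:2611.10481.

\bibitem{DFKNS} C. Dwork, U. Feige, J. Kilian, M. Naor and S. Safra, \emph{Low
communication 2-prover zero-knowledge proofs for NP}, CRYPTO 1992.

\bibitem{FMS} H. Fu, C. Miller and W. Slofstra, \emph{The membership problem for
constant-sized quantum correlations is undecidable}, arXiv:2101.11087.

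\bibitem{FQXY} H. Fu, M. Qin, H. Xu and P. Yao, \emph{MIP$^*$=RE and
MIP$^*_0=\Pi^0_2$ without recursive compression}, arXiv:2612.47651.

\bibitem{GH} I. Goldbring and B. Hart, \emph{The universal theory of the
hyperfinite II$_1$ factor is not computable}, Bull. Symb. Log. \textbf{30}
(2024).

\bibitem{GH2} I. Goldbring and B. Hart, \emph{Operator algebras with
hyperarithmetic theory}, J. Logic Comput. \textbf{31} (2021).

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen,
\emph{MIP*=RE}, arXiv:2001.04383.

\bibitem{JS} C. Jockusch and R. Soare, \emph{$\Pi^0_1$ classes and degrees of
theories}, Trans. Amer. Math. Soc. \textbf{173} (1972).

\bibitem{KPS} S.-J. Kim, V. Paulsen and C. Schafhauser, \emph{A synchronous game
for binary constraint systems}, J. Math. Phys. \textbf{59} (2018).

\bibitem{MS} K. Mastel and W. Slofstra, \emph{Two prover perfect zero knowledge
for MIP*}, STOC 2024.

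\bibitem{Mer} N. D. Mermin, \emph{Simple unified form for the major
no-hidden-variables theorems}, Phys. Rev. Lett. \textbf{65} (1990).

\bibitem{Moo} C. Moore, \emph{Unpredictability and undecidability in dynamical
systems}, Phys. Rev. Lett. \textbf{64} (1990).

\bibitem{Mos} Y. Moschovakis, \emph{Descriptive Set Theory}, second edition,
American Mathematical Society, 2009.

\bibitem{MNY} H. Mousavi, S. S. Nezhadi and H. Yuen, \emph{Nonlocal games,
compression theorems, and the arithmetical hierarchy}, STOC 2022.

\bibitem{NPS} R. Nicoara, S. Popa and R. Sasyk, \emph{On II$_1$ factors arising
from 2-cocycles of w-rigid groups}, J. Funct. Anal. \textbf{242} (2007).

\bibitem{Oz} N. Ozawa, \emph{There is no separable universal II$_1$-factor},
Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{Slo} W. Slofstra, \emph{The set of quantum correlations is not closed},
Forum Math. Pi \textbf{7} (2019).

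\end{thebibliography}

\end{document}
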